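\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\GF}{\mathrm{GF}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\POmega}{\mathrm{P}\Omega}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\A}{\mathrm{A}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bT}{\mathbf{T}}
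\newcommand{\ov}{\overline}

\begin{document}

\title[Semisimple classes and the modular group]{Products of semisimple classes in groups of Lie type with an application to quotients of the modular group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A generating triple $(x,y,z)$ of a finite group $G$ with $xyz=1$ exhibits $G$ as the automorphism group of a regular dessin. Fairbairn, Magaard and Parker \cite{FMP} constructed enough such triples to show that every finite quasisimple group other than $\SL_2(5)$ and $\Alt(5)$ is a Beauville group. In the groups of Lie type their main source of triples is a theorem of Gow \cite{Gow}: the product of two classes of regular semisimple elements contains every non-central semisimple element. This theorem holds over every finite field, but in large rank it says nothing about generators of small order, as these are far from regular. The oldest question about generating triples lies at that other extreme.

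\begin{definition}
A group is \emph{$(2,3)$-generated} if it is generated by an element of order $2$ and an element of order $3$.
\end{definition}

A non-abelian simple group is $(2,3)$-generated precisely when it is a quotient of the modular group $\PSL_2(\mathbb Z)$. The problem of listing these groups goes back to Miller \cite{Miller} in 1901. In this paper we complete its solution.

\begin{theorem}\label{main}
A non-abelian finite simple group is $(2,3)$-generated if and only if it is not isomorphic to one of the following.
\begin{enumerate}
\item $\PSp_4(2^f)$ with $f\ge 2$, $\PSp_4(3^f)$ with $f\ge 1$, or ${}^2\B_2(2^{2f+1})$ with $f\ge 1$.
\item $\Alt(6)$, $\Alt(7)$, $\Alt(8)$, $\M_{11}$, $\M_{22}$, $\M_{23}$ or $\mathrm{McL}$.
\item $\PSL_3(4)$, $\PSU_3(3)$, $\PSU_3(5)$, $\PSU_4(3)$, $\PSU_5(2)$, $\Omega_8^+(2)$ or $\POmega_8^+(3)$.
\end{enumerate}
\end{theorem}

Theorem~\ref{main} rests on the work of many authors. The principal earlier results are these.
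\begin{itemize}
\item The alternating groups were settled by Miller \cite{Miller}, the sporadic groups by Woldar \cite{Woldar}, and the exceptional groups of Lie type by Malle and by L\"ubeck and Malle \cite{LM}.
\item Liebeck and Shalev \cite{LS} proved by probabilistic methods that all but finitely many simple classical groups other than $\PSp_4(2^f)$ and $\PSp_4(3^f)$ are $(2,3)$-generated. Their theorem does not identify the exceptions. For $\PSp_4(q)$ see also \cite{CDM}.
\item Long sequences of explicit constructions were completed for the linear groups by Pellegrini \cite{PelL}, and for the unitary and symplectic groups by Pellegrini and Tamburini Bellani \cite{PTU,PTS}.
\item The orthogonal groups of dimension $7$ and $8$ are treated in \cite{Pel7,PT8,Vs}. Those of odd dimension at least $9$ are treated in \cite{PTO}, together with $\Omega_{4k}^+(q)$ for $k\ge3$ and $q$ odd, and $\Omega_{4k+2}^{\pm}(q)$ for $k\ge 4$ and $q\equiv\pm1\pmod 4$.
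\end{itemize}
To our knowledge, the problem has remained open for the other orthogonal groups of even dimension at least $10$. In particular no complete result was available in characteristic $2$. We prove that no further exceptions occur.

\begin{theorem}\label{orth}
For every $m\ge5$, every prime power $q$ and either sign $\varepsilon$, the group $\Omega_{2m}^\varepsilon(q)$ is $(2,3)$-generated.
\end{theorem}

We quote \cite{PTO} for the family $\Omega^+_{4k}(3^f)$. All the other groups in Theorem~\ref{orth} are handled by a single argument, which uses neither explicit matrices nor a computer.

The argument depends on a generalization of Gow's Theorem to classes that need not be regular, and this is our second main result. For a semisimple element $x$ of a classical group, put $d(x)=0$ if $x$ is regular. Otherwise let $d(x)$ be the largest dimension of an eigenspace of $x$ on the natural module, taken over the algebraic closure.

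\begin{theorem}\label{products}
Let $k\ge3$ and let $x_1,\dots,x_k$ be semisimple elements of $G$. Then $1\in x_1^G\cdots x_k^G$ in each of the following cases.
\begin{enumerate}
\item $G=\SL_n(q)$ or $\SU_n(q)$, and $\sum d(x_i)<(k-2)n$.
\item $G=\Spin_n^\varepsilon(q)$ with $n\ge8$ even and $q$ odd, and $\sum d(x_i)<(k-2)(n-2)$.
\item $G=\Omega_n^\varepsilon(q)$ with $n\ge 8$ even and $q$ even, and $\sum d(x_i)\le(k-2)(n-2)-4$.
\end{enumerate}
\end{theorem}

There is no restriction on $q$, and there are no unspecified constants. When $k=3$ and two of the elements are regular, part (i) is Gow's Theorem for $\SL_n(q)$ and $\SU_n(q)$. When just one is regular, it says that $x^Gy^G$ contains every regular semisimple element as soon as $d(x)+d(y)<n$. By contrast, if $d(x)+d(y)>n$ then every conjugate of $x$ shares an eigenvector with $y$. Theorem~\ref{general} gives a version for groups of any Lie type in good characteristic, with a hypothesis that involves only the Weyl group.

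Gow's idea is that, modulo the defining prime $p$, only the Steinberg character contributes to the structure constant. We show that the Steinberg term has strictly the smallest $p$-adic valuation in a much wider range. To do so we prove a lower bound for the valuation of a character value at a semisimple element. It is a $p$-adic counterpart of the upper bounds for absolute values due to Bezrukavnikov, Liebeck, Shalev and Tiep \cite{BLST}, which were applied to structure constants for large $q$ in \cite{LST}. Those bounds contain a factor depending on the rank. Ours does not, because a sum of many terms of high valuation still has high valuation. For $\GL_n$ there is a related computation, by Hausel, Letellier and Rodriguez-Villegas \cite{HLRV}, of the constant term of the counting polynomial of a generic character variety.

We apply the method to write any element $w$ of $\Omega_{2m}^\varepsilon(q)$ with distinct eigenvalues as $xy$, where $x^2=y^3=1$ and $y^2+y+1$ has rank at most $2$. In characteristic $2$ the involution $x$ is not semisimple, and we obtain it from the fact that a certain structure constant is odd. The rank condition leaves so little room that $\langle x,y\rangle$ is absolutely irreducible when $w$ is well chosen. As in \cite{LM,FMP}, generation then follows from the known overgroups of $w$.

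Section~\ref{S2} records the results on overgroups and three elementary lemmas. The valuation bound is proved in Section~\ref{S3}. Section~\ref{S4} makes it explicit in types $\A$ and $\D$ and proves Theorem~\ref{products}. The orthogonal groups are the subject of Section~\ref{S5}, and Section~\ref{S6} assembles the proof of Theorem~\ref{main}. The classification of the finite simple groups is needed for Theorems~\ref{main} and~\ref{orth}, but not for Theorem~\ref{products}.

\section{Preliminary results}\label{S2}

Throughout, $q$ is a power of the prime $p$. A subgroup of $\GL(V)$, where $V$ is a vector space over $\GF(q)$, is an \emph{extension field group} if it normalizes a subfield of $\mathrm{End}(V)$ that properly contains $\GF(q)$. A \emph{Singer element} of $\Omega_{2m}^-(q)$ is an irreducible element of order $(q^m+1)/\gcd(2,q-1)$.

\begin{theorem}[Bereczky \cite{Ber}]\label{Singer}
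For $m\ge5$, a proper subgroup of $\Omega_{2m}^-(q)$ that contains a Singer element is an extension field group.
\end{theorem}

\begin{theorem}\label{ppd}
Let $n\ge10$ and $t$ be even, with $n/2<t\le n-2$ and
$$(t,q)\notin\{(6,2),(10,2),(12,2),(18,2),(6,3),(6,5)\}.$$
An irreducible proper subgroup $H$ of $\Omega_n^\varepsilon(q)$ that contains an element of order $q^{t/2}+1$ is an extension field group.
\end{theorem}

\begin{proof}
Write $q=p^f$. Let $\lambda$ be the largest power of the largest Zsigmondy prime for $\langle p,tf\rangle$ that divides $p^{tf}-1$. Then $\lambda$ divides $q^{t/2}+1$, and $\lambda>tf+1$ by Feit's theorem \cite{Feit}. We apply \cite[Lemma 3.2]{FMP}, which is a consequence of \cite{GPPS}. It shows that $H$ is as in Example 2.1, 2.4 or 2.8 of \cite{GPPS}, or that $n\le9$, or that $F^*(H)/Z(F^*(H))\cong\PSL_2(s)$ with $s=2t+1$ and $n=(s\pm1)/2$. The last possibility gives $n\le t+1$, and Example 2.8 requires $n\le9$. Example 2.1 consists of the classical groups over subfields of $\GF(q)$. Proper subfields are excluded by \cite[Lemma 3.3]{FMP}, so this case gives $H=\Omega_n^\varepsilon(q)$. Example 2.4 consists of extension field groups.
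\end{proof}

The next lemma is a form of the familiar congruence for the square of a class sum modulo $2$.

\begin{lemma}\label{parity}
Let $C$ be a conjugacy class of a finite group and let $w$ be an element of the group. Suppose that the number of pairs $(y_1,y_2)\in C\times C$ with $y_1y_2=w^2$ is odd. Then $w=xy$ with $x^2=1$ and $y\in C$.
\end{lemma}

\begin{proof}
The set $\{y\in C\mid y^{-1}w^2\in C\}$ has odd size. It is preserved by the map $y\mapsto wy^{-1}w$, whose square is the identity. A fixed point $y$ of this map satisfies $(wy^{-1})^2=1$.
\end{proof}

\begin{lemma}\label{quadratic}
Let $x$ and $y$ be linear maps acting irreducibly on a finite-dimensional space $M$ over an algebraically closed field. If $x^2=1$ and $y^2+y+1=0$, then $\dim M\le2$.
\end{lemma}

\begin{proof}
The map $xy+yx+x$ commutes with $x$ and $y$, so it is a scalar. Hence $\langle u,xu\rangle$ is invariant for any eigenvector $u$ of $y$.
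\end{proof}

\begin{lemma}\label{pairs}
Let $\sim$ and $\approx$ be equivalence relations on a set of size $n$, and suppose that each $\approx$-class has size at most $d$. Then
$$|\{(u,u')\mid u\approx u',\ u\not\sim u'\}|\le\frac dn\,|\{(u,u')\mid u\not\sim u'\}|.$$
\end{lemma}

\begin{proof}
Let the $\sim$-classes have sizes $r_i$, the $\approx$-classes sizes $s_j$, and their intersections sizes $n_{ij}$. By the Cauchy--Schwarz inequality, $\sum_j n_{ij}^2/s_j\ge r_i^2/n$. Therefore
$$\sum_j\Big(s_j^2-\sum_in_{ij}^2\Big)\le d\sum_j\Big(s_j-\sum_i\frac{n_{ij}^2}{s_j}\Big)\le\frac dn\Big(n^2-\sum_ir_i^2\Big).\qedhere$$
\end{proof}

\section{A generalization of Gow's Theorem}\label{S3}

Let $\bG_0$ be a simple, simply connected algebraic group with a Frobenius endomorphism $F$ that defines it over $\GF(q)$. Embed $\bG_0$, compatibly with $F$, as the derived subgroup of a connected reductive group $\bG$ with connected centre. Put $G_0=\bG_0^F$ and $G=\bG^F$. Centralizers of semisimple elements of $\bG$ are connected, and $G=G_0\bT^F$ for each $F$-stable maximal torus $\bT$. In particular $x^G=x^{G_0}$ for semisimple $x\in G_0$.

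Let $\Phi$ be the root system, $W$ the Weyl group and $N=|\Phi^+|$. We assume that either $p$ is good for $\Phi$, or $p=2$ and $G_0\cong\Omega_{2m}^\varepsilon(q)$. Fix a $p$-adic valuation $v$ on $\ov{\mathbb Q}$ with $v(q)=1$.

A \emph{subsystem} is a subset $\Phi'$ of $\Phi$ that is stable under its own reflections, and $W(\Phi')$ is the group these reflections generate. Let $S^i$ be the $i$th symmetric power of the reflection representation of $W$. For $\varphi\in\Irr(W(\Phi'))$, the least $i$ such that $\varphi$ occurs in $S^i$ is denoted by $b(\varphi)$.

\begin{definition}
Let $\Sigma$ and $\Phi'$ be subsystems and let $\varphi\in\Irr(W(\Phi'))$. Let $b_\Sigma(\varphi)$ be the least $i$ such that the restrictions of $\varphi$ and $S^i$ to $W(\Sigma\cap\Phi')$ have a common constituent. Put
$$\delta_\Sigma(\varphi)=|\Sigma^+|-b_\Sigma(\varphi)\qquad\text{and}\qquad\alpha(\Sigma)=\max\frac{\delta_\Sigma(\varphi)}{N-b(\varphi)},$$
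where the maximum is over all pairs $(\Phi',\varphi)$ with $b(\varphi)<N$. For a semisimple element $x$, put $\alpha(x)=\alpha(\Sigma)$, where $\Sigma$ is the root system of $C_\bG(x)$.
\end{definition}

Note that $\alpha(x)\ge0$, and that $\alpha(x)=0$ if $x$ is regular.

We now recall what we need from Deligne--Lusztig theory \cite{DL,Carter}. Fix an $F$-stable maximal torus $\bT$ with cocharacter group $Y$. Then $F$ acts on $Y$ as $q\sigma$, where $\sigma$ has finite order and normalizes $W$. For $w\in W$ let $\bT_w$ be the corresponding twisted torus. We identify $\bT$ with $Y\otimes\mathbb Z_{(p)}/\mathbb Z$, and $\bT_w^F$ with $\bT^{wF}$. The characters of $\bT_w^F$ are then indexed by the $\xi\in\mathrm{Hom}(Y,\mathbb Z_{(p)}/\mathbb Z)$ that are fixed by $wF$. If $\eta\in Y\otimes\mathbb Z_{(p)}$ represents $x\in\bT^{wF}$, the character indexed by $\xi$ has value
\begin{equation}\label{theta}
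\theta_{w,\xi}(x)=\exp\big(2\pi i\,\xi((wF-1)\eta)\big).
\end{equation}
Write $R_w(\xi)$ for the associated Deligne--Lusztig character of $G$. Since the centre of $\bG$ is connected, the stabilizer of $\xi$ in $W$ is $W(\Phi_\xi)$, where $\Phi_\xi=\{\beta\mid\xi(\beta^\vee)=0\}$.

Lusztig attaches to each $\chi\in\Irr(G)$ a $W$-orbit of pairs $(\xi,\mathcal F)$, where $\mathcal F$ is a family of irreducible characters of $W(\Phi_\xi)$. We say that the members of these families are \emph{associated with} $\chi$. Let $a=a(\chi)$ be the $a$-invariant of $\mathcal F$. If $p$ is good, put $e=e(\chi)=0$. Otherwise define $e$ by the condition that the finite group attached to $\mathcal F$ is elementary abelian of order $2^e$.

\begin{theorem}[Lusztig {\cite[Chapter 4, especially 4.23 and 4.26]{Lu}}]\label{Lusztig}
Let $\chi\in\Irr(G)$.
\begin{enumerate}
\item We have $\langle\chi,R_w(\xi)\rangle=0$ unless $\xi$ belongs to one of the pairs $(\xi,\mathcal F)$ attached to $\chi$. For such a $\xi$, and for $w$ in the coset of $W(\Phi_\xi)$ defined by $wF\xi=\xi$,
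$$\langle\chi,R_w(\xi)\rangle=\sum_\varphi c_\varphi\,\tr(w\sigma,\widetilde\varphi).$$
Here $\varphi$ runs over the $w\sigma$-stable members of $\mathcal F$, and $\widetilde\varphi$ is an extension of $\varphi$ to the finite group $\langle W(\Phi_\xi),w\sigma\rangle$. The $c_\varphi$ do not depend on $w$, and $v(c_\varphi)\ge-e\,v(2)$.
\item We have $v(\chi(1))=a-e\,v(2)$, and $a\le b(\varphi)$ for every $\varphi$ associated with $\chi$.
\item We have $a=N$ if and only if $\chi=\lambda\St$, where $\St$ is the Steinberg character and $\lambda\in\Irr(G/G_0)$. Otherwise $a<N$, and $b(\varphi)<N$ for every $\varphi$ associated with $\chi$.
\end{enumerate}
\end{theorem}

The $c_\varphi$ are, up to sign, entries of the Fourier matrix of $\mathcal F$. Their denominators involve only bad primes, and in type $\D$ they are equal to $\pm2^{-e}$. The following lemma is the valuation bound described in the introduction.

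\begin{lemma}\label{valuation}
Let $\chi\in\Irr(G)$. Suppose that one of the following holds.
\begin{enumerate}
\item $x\in G$ is semisimple, $\bC=C_\bG(x)$ and $c=\chi(x)$.
\item $\bC$ is an $F$-stable Levi complement in an $F$-stable parabolic subgroup with unipotent radical $\mathbf Q$, and $c$ is the multiplicity of the trivial character in the restriction of $\chi$ to $\mathbf Q^F$.
\end{enumerate}
Let $\Sigma$ be the root system of $\bC$, and let $\delta_\Sigma(\chi)$ be the maximum of $\delta_\Sigma(\varphi)$ over all $\varphi$ associated with $\chi$. Then
$$v(c)\ge|\Sigma^+|-\delta_\Sigma(\chi)-e\,v(2).$$
\end{lemma}

\begin{proof}
In case (ii) put $x=1$. Choose $\bT$ inside an $F$-stable Borel subgroup of $\bC$, and let $H=\bigoplus H^i$ be the coinvariant algebra of $W(\Sigma)$. For $w\in W(\Sigma)$, the Deligne--Lusztig characters of $\bC^F$ attached to $\bT_w$ have degree
$$D(w)=\sum_i\tr(w\sigma,H^i)\,q^i.$$
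The formula for character values at semisimple elements \cite[7.6]{DL} gives
\begin{equation}\label{value}
c=\frac1{|W(\Sigma)|}\sum_{w\in W(\Sigma)}\ \sum_{wF\xi=\xi}D(w)\,\theta_{w,\xi}(x)\,\langle\chi,R_w(\xi)\rangle .
\end{equation}
In case (ii) we have applied that formula in $\bC^F$ to the Harish-Chandra restriction of $\chi$, which has degree $c$, and used the transitivity of Lusztig induction.

The summand in \eqref{value} is invariant under the action of $W(\Sigma)$ on the pairs $(w,\xi)$. So $c$ is a sum, over representatives $\xi$ of the $W(\Sigma)$-orbits, of the terms
\begin{equation}\label{orbit}
\frac1{|K|}\sum_{w\in W(\Sigma),\ wF\xi=\xi}D(w)\,\theta_{w,\xi}(x)\,\langle\chi,R_w(\xi)\rangle,
\end{equation}
where $K$ is the stabilizer of $\xi$ in $W(\Sigma)$. Let $R=W(\Sigma\cap\Phi_\xi)$. The quotient $K/R$ is the component group of the centralizer of a semisimple element in the dual group of $\bC$. Its order is therefore prime to $p$ \cite[II, \S4]{SS}.

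The elements $w$ in \eqref{orbit} form a union of cosets $Rw_1$. We claim that $\theta_{w,\xi}(x)$ is constant on each coset. Let $\beta\in\Sigma\cap\Phi_\xi$. Replacing $w$ by $s_\beta w$ changes $(wF-1)\eta$ by $-\beta(wF\eta)\beta^\vee$. The coefficient $\beta(wF\eta)$ is an integer because $\beta(x)=1$, and $\xi(\beta^\vee)=0$. The claim now follows from \eqref{theta}.

By Theorem~\ref{Lusztig}(i), the contribution of $Rw_1$ to \eqref{orbit} is $\theta_{w_1,\xi}(x)/|K:R|$ times
$$\sum_{i,\varphi}c_\varphi\,q^i\,\frac1{|R|}\sum_{r\in R}\tr(rw_1\sigma,H^i\otimes\widetilde\varphi).$$
The inner average is the trace of $w_1\sigma$ on the $R$-fixed subspace of $H^i\otimes\widetilde\varphi$. It is a sum of roots of unity. It vanishes unless $H^i$ and the real character $\varphi$ have a common constituent on $R$. Since $H^i$ is a quotient of $S^i$, this requires $i\ge b_\Sigma(\varphi)$. Hence every non-zero term has valuation at least $b_\Sigma(\varphi)-e\,v(2)$ for some $\varphi$ associated with $\chi$.
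\end{proof}

\begin{theorem}\label{general}
Let $k\ge3$, let $x_1,\dots,x_k\in G_0$ be semisimple, and suppose that
$$\kappa=k-2-\sum_i\alpha(x_i)>0.$$
If $p$ is bad, suppose also that $\kappa(N-a(\chi))>2e(\chi)$ for all $\chi\in\Irr(G)$ with $e(\chi)>0$. Then $1\in x_1^{G_0}\cdots x_k^{G_0}$.
\end{theorem}

\begin{proof}
By the Frobenius formula it suffices to show that
$$\sum_{\chi\in\Irr(G)}\frac{\chi(x_1)\cdots\chi(x_k)}{\chi(1)^{k-2}}\ne0.$$
Let $N_i$ be the number of positive roots of $C_\bG(x_i)$. Then $\St(x_i)=\pm q^{N_i}$ and $\St(1)=q^N$. The characters $\lambda\St$ all make the same contribution, and their number $|G:G_0|$ is prime to $p$. So their total contribution has valuation $v_0=\sum N_i-(k-2)N$.

Let $\chi$ be any other character. For $\varphi$ associated with $\chi$ we have $0<N-b(\varphi)\le N-a$. Lemma~\ref{valuation} therefore gives
$$v(\chi(x_i))\ge N_i-\alpha(x_i)(N-a)-e\,v(2).$$
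By Theorem~\ref{Lusztig}(ii), the contribution of $\chi$ has valuation at least $v_0+\kappa(N-a)-2e\,v(2)$. This exceeds $v_0$ because $v(2)\le1$. Thus the whole sum has valuation $v_0$.
\end{proof}

\section{Estimates in Weyl groups of types $\A$ and $\D$}\label{S4}

Let $\Phi=\{\pm\epsilon_i\pm\epsilon_j\}$ have type $\D_m$, where $m\ge4$. A subsystem $\Phi'$ partitions the coordinates $\{1,\dots,m\}$ into sets $I$ of two kinds. On an \emph{$\A$-set}, which may be a single point, $\Phi'$ consists of the roots $s_i\epsilon_i-s_j\epsilon_j$ for some choice of signs $s_i$. On a \emph{$\D$-set} it consists of all the roots $\pm\epsilon_i\pm\epsilon_j$.

An irreducible character $\varphi$ of $W(\Phi')$ is labelled by a partition for each $\A$-set and by a pair of partitions $(\lambda,\mu)$ for each $\D$-set, together with a sign when $\lambda=\mu$. We use the conventions of \cite[Chapter 5]{GP}, so that the trivial character of a symmetric group has one row.

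A \emph{block system} for $\varphi$ is a division of each set $I$ into \emph{blocks} whose sizes are the column lengths of its label. We speak of $\A$-blocks and $\D$-blocks according to the kind of $I$. A $\D$-block has \emph{colour} $0$ if it comes from $\lambda$ and colour $1$ if it comes from $\mu$. For a subset $J$ of a $\D$-set, let $\nu(J)$ be the smaller of the numbers of coordinates in $J$ of the two colours. Let $\Psi$ be the set of roots of $\Phi'$ that are supported on a single block. The same terminology applies when $\Phi$ has type $\A$, and then there are no $\D$-sets.

\begin{lemma}\label{blocks}
Given $\Sigma$, $\Phi'$ and $\varphi$, there is a block system for $\varphi$ such that
$$N-b(\varphi)=|\Phi^+\setminus\Psi|-\sum_I\nu(I)\quad\text{and}\quad\delta_\Sigma(\varphi)\le|\Sigma^+\setminus\Psi|-\sum_{I,J}\nu(I\cap J).$$
Here $I$ runs over the $\D$-sets of $\Phi'$ and $J$ runs over those of $\Sigma$.
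\end{lemma}

\begin{proof}
The first equation holds for every block system. It is the standard formula for $b(\varphi)$ \cite[5.4--5.6]{GP}.

Enlarge $W(\Phi')$ to a group $\widehat W$ by adjoining the reflections in $\epsilon_i$ for all $i$ in the $\D$-sets. Then $\varphi$ lies under the character $\widehat\varphi$ of $\widehat W$ with the same label. Let $L\le\widehat W$ be generated by the reflections in $\Psi$ and the adjoined reflections. Then $\widehat\varphi$ is a constituent of the character induced from a linear character of $L$ \cite[5.4, 5.5]{GP}. This linear character takes the value $-1$ on the reflections in $\Psi$, and the value $(-1)^j$ on the reflection in $\epsilon_i$ when $i$ has colour $j$.

Similarly, enlarge $R=W(\Sigma\cap\Phi')$ to $\widehat R\le\widehat W$ by adjoining the reflections in $\epsilon_i$ for all $i$ in the sets $I\cap J$. Put $h=b_\Sigma(\varphi)$. As $\widehat R/R$ is abelian, there are a constituent $\rho$ of the restriction of $\widehat\varphi$ to $\widehat R$, and a linear character $\zeta$ of $\widehat R/R$, such that $\rho\zeta$ occurs in $S^h$. By Mackey's formula we may choose the block system so that $\rho$ contains the above linear character on $\widehat R\cap L$.

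The character $\zeta$ takes the same value on all the reflections in $\epsilon_i$ with $i$ in a given set $I\cap J$. So there is a non-zero polynomial of degree $h$ which is negated by the reflections in $\Sigma\cap\Psi$ and also, for each $I\cap J$, by the reflections in $\epsilon_i$ for all $i\in I\cap J$ of one of the two colours. This polynomial is divisible by each of the corresponding linear forms. Hence $h\ge|\Sigma^+\cap\Psi|+\sum\nu(I\cap J)$.
\end{proof}

\begin{lemma}\label{family}
Let $p=2$ and let $\Phi$ have type $\D_m$. Suppose that $\varphi$ is associated with $\chi$ and that $e=e(\chi)\ge1$. Then at least $e+1$ coordinates lie outside any given block of a block system for $\varphi$.
\end{lemma}

\begin{proof}
As $\xi$ has odd order, $\Phi_\xi$ has at most one $\D$-set. Since $e\ge1$ it has exactly one; let $(\lambda,\mu)$ be the label of $\varphi$ there. The rows of the symbol of $(\lambda,\mu)$ are $\beta$-sets of the same size $r$ for $\lambda$ and $\mu$, and their symmetric difference has size $2e+2$ \cite[4.6]{Lu}. The $\beta$-set of a partition with Durfee square of side $s$ arises from $\{0,\dots,r-1\}$ by replacing $s$ elements. So if $s_1\ge s_2$ are the sides of the two Durfee squares, then $e+1\le s_1+s_2$.

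If $s_1\ge2$, the number of boxes outside any one column is at least $s_1^2+s_2^2-s_1\ge s_1+s_2$. Otherwise $s_1=s_2=e=1$. Then $\lambda$ and $\mu$ are hooks with different arm lengths, and so they have at least three columns between them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{products}]
Let $x$ be semisimple and not regular, let $\Sigma$ be the root system of its centralizer, and put $d=d(x)$. We bound $\alpha(x)$ using the block system of Lemma~\ref{blocks}. Consider the $n$ weights of the natural module, and write $u\approx u'$ if $u(x)=u'(x)$.

In type $\A$, write $u\sim u'$ if $u$ and $u'$ lie in the same block. Lemmas~\ref{pairs} and~\ref{blocks} give $\alpha(x)\le d/n$. So (i) follows from Theorem~\ref{general}.

In type $\D_m$ we have $n=2m$ and the weights are the $\pm\epsilon_i$. Write $u\sim u'$ if $u=u'$, or $u-u'\in\Psi$, or $u=-u'$ and the corresponding coordinate lies in a $\D$-block. Let $E$ be the number of ordered pairs with $u\not\sim u'$, and let $E_0$ be the number of weights coming from $\A$-blocks. Each root is a difference of weights in two ways, so $|\Phi^+\setminus\Psi|=(E-E_0)/4$. By Lemma~\ref{pairs}, $\delta_\Sigma(\varphi)\le dE/4n$.

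A weight from an $\A$-block is inequivalent to at least $m$ weights. Now let $I$ be a $\D$-set with $n_0$ and $n_1$ coordinates of the two colours. Its weights are the first members of at least
$$8n_0n_1+4|I|(m-|I|)\ge4|I|\nu(I)+8\nu(I)(m-|I|)\ge4m\,\nu(I)$$
inequivalent pairs. Thus $E_0+4\sum\nu(I)\le E/m$, and
\begin{equation}\label{lower}
N-b(\varphi)\ge\Big(1-\frac1m\Big)\frac E4.
\end{equation}
It follows that $\alpha(x)\le d/(n-2)$, and Theorem~\ref{general} gives (ii).

In case (iii) we have $\kappa\ge2/(m-1)$. Let $e(\chi)\ge1$ and let $\varphi$ be associated with $\chi$. If the blocks have sizes $c$, then $E/4\ge m^2-\sum c^2\ge m(m-\max c)\ge m(e+1)$ by Lemma~\ref{family}. So \eqref{lower} gives $N-a\ge(m-1)(e+1)$. Therefore $\kappa(N-a)>2e$, and Theorem~\ref{general} applies.
\end{proof}

For Theorem~\ref{orth} we need sharper estimates for two particular subsystems of $\D_m$. In both proofs we use the block system of Lemma~\ref{blocks}, and $P$ denotes the number of unordered pairs of coordinates that lie in different blocks. With $c$ running over the sizes of the $\A$-blocks, we have
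\begin{equation}\label{Nb}
N-b(\varphi)=2P+\sum_{\A}\binom c2-\sum_I\nu(I).
\end{equation}

\begin{lemma}\label{estA}
Let $\Sigma$ have type $\A_{m-2}$, with $\A$-sets $\{1,\dots,m-1\}$ and $\{m\}$. If $b(\varphi)<N$, then $N-b(\varphi)-2\delta_\Sigma(\varphi)\ge1$. If moreover $p=2$ and $\varphi$ is associated with $\chi$, then $N-b(\varphi)-2\delta_\Sigma(\varphi)\ge e(\chi)+1$.
\end{lemma}

\begin{proof}
Let $B_0$ be the block containing the coordinate $m$, and let $c_0=|B_0|$. Each pair of coordinates in $\{1,\dots,m-1\}$ supports exactly one positive root of $\Sigma$. Exactly $P-(m-c_0)$ of these pairs lie in different blocks. The pairs inside a $\D$-block give roots in $\Psi$. The coordinates of an $\A$-block, other than $m$, fall into two classes according as the signs defining $\Sigma$ and $\Phi'$ agree or not. If these classes have sizes $c_+$ and $c_-$, the block supports $c_+c_-$ roots of $\Sigma^+\setminus\Psi$. Hence
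$$N-b(\varphi)-2\delta_\Sigma(\varphi)\ge2(m-c_0)+\sum_\A\Big(\binom c2-2c_+c_-\Big)-\sum_I\nu(I).$$

The summand for an $\A$-block other than $B_0$ is at least $-c/2$. If $B_0$ is an $\A$-block, its summand is at least $(c_0-1)/2$. Also $\sum\nu(I)$ is at most the number of coordinates in $\D$-blocks other than $B_0$. So the right side is at least $m-c_0$, and it is positive if $B_0$ is an $\A$-block of size $m$. The only remaining case with $c_0=m$ is that of a single $\D$-block, and there $b(\varphi)=N$. This proves the first assertion. The second now follows from Lemma~\ref{family}.
\end{proof}

\begin{lemma}\label{estD}
Let $\Sigma$ have just two sets $J$ and $J'$, both of them $\D$-sets, whose sizes differ by at most $1$. Then $2\delta_\Sigma(\varphi)\le N-b(\varphi)$ for every $\varphi$.
\end{lemma}

\begin{proof}
For each block $B$ put $t=|B\cap J|-|B\cap J'|$. Then $(\sum t)^2$ is $0$ if $m$ is even and $1$ if $m$ is odd. We compute $|\Phi^+\setminus\Psi|-2|\Sigma^+\setminus\Psi|$. Two different blocks contribute $-2t_1t_2$, and these contributions add up to $\sum t^2-(\sum t)^2$. The roots inside an $\A$-block of size $c$ contribute $(c-t^2)/2$. Lemma~\ref{blocks} therefore gives
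$$N-b(\varphi)-2\delta_\Sigma(\varphi)\ge\sum_\A\frac{c+t^2}2+\sum_IE_I-\Big(\sum t\Big)^2,$$
where
$$E_I=\sum_{B\subseteq I}t^2-\nu(I)+2\nu(I\cap J)+2\nu(I\cap J').$$

Let $\tau_0$ and $\tau_1$ be the sums of $t$ over the blocks in $I$ of colour $0$ and of colour $1$. Then $\sum_{B\subseteq I}t^2\ge|\tau_0|+|\tau_1|$. Moreover
$$2\nu(I\cap J)\ge\nu(I)+\min(\tau_0,\tau_1),\qquad2\nu(I\cap J')\ge\nu(I)-\max(\tau_0,\tau_1).$$
Thus $E_I\ge\nu(I)\ge0$, and the lemma holds if $m$ is even.

If $\nu(I)=0$, then $E_I=\sum_{B\subseteq I}t^2$. So $E_I\ge1$ whenever $|I|$ is odd. Each $\A$-block also contributes at least $1$. If $m$ is odd, there is an $\A$-block or a $\D$-set of odd size, and the lemma holds in this case too.
\end{proof}

\section{Orthogonal groups}\label{S5}

In this section $m\ge5$ and $\Omega=\Omega_{2m}^\varepsilon(q)$. We write $V$ for the natural module and $\ov V$ for its extension to the algebraic closure of $\GF(q)$. If $m$ is even, put $l=m/2$. If $m$ is odd, let $l$ be whichever of $(m\pm1)/2$ is even.

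\subsection{Factorizing regular elements}

\begin{proposition}\label{factor}
Suppose that $w\in\Omega$ has $2m$ distinct eigenvalues. Then $w=xy$ for some $x,y\in\Omega$ such that $x^2=y^3=1$ and $y^2+y+1$ has rank at most $2$ on $V$. If $p$ is odd, we may arrange that the $(-1)$-eigenspace of $x$ has dimension $2l$.
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{S3} with $G_0=\Spin_{2m}^\varepsilon(q)$, and we denote elements of $\Omega$ and chosen preimages in $G_0$ by the same letters. The element $w$ is regular semisimple.

If $p\ne3$, then $V$ is the orthogonal sum of a non-degenerate plane and $m-1$ planes each of which has a rotation of order $3$. Let $y_0\in\Omega$ be trivial on the first plane and be such a rotation on each of the others. Then $y_0^2+y_0+1$ has rank $2$. The root system $\Sigma$ of the centralizer of $y_0$ is as in Lemma~\ref{estA}. Put $c(\chi)=\chi(y_0)$.

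If $p=3$, let $Q$ be the unipotent radical of the stabilizer of a totally singular $(m-1)$-space $U$. The root system $\Sigma$ of a Levi complement is again as in Lemma~\ref{estA}. For $y\in Q$ we have $(y-1)^3=0$, so $y^3=1$. The map $y^2+y+1=(y-1)^2$ factors through $U^\perp/U$, and so has rank at most $2$. Let $c(\chi)$ be the multiplicity of the trivial character in the restriction of $\chi$ to $Q$.

In both cases $c(\St)=\pm q^{N_1}$, where $N_1=|\Sigma^+|$.

Suppose first that $p=2$, so that we may take $G=G_0\cong\Omega$. The number of pairs of conjugates of $y_0$ with product $w^2$ is
$$\frac{|y_0^G|^2}{|G|}\sum_\chi\frac{c(\chi)^2\,\ov{\chi(w^2)}}{\chi(1)}.$$
The factor in front of the sum has valuation $N-2N_1$. As $w^2$ is regular semisimple, the Steinberg term has valuation $2N_1-N$. For $\chi\ne\St$, Lemma~\ref{estA} and Theorem~\ref{Lusztig} give $N-a-2\delta_\Sigma(\chi)\ge e+1$. Since $\chi(w^2)$ is an algebraic integer, Lemma~\ref{valuation} shows that the term for $\chi$ has valuation at least
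$$2\big(N_1-\delta_\Sigma(\chi)-e\,v(2)\big)-\big(a-e\,v(2)\big)\ge2N_1-N+1.$$
The number of pairs is therefore odd, and Lemma~\ref{parity} gives the result.

Now suppose that $p$ is odd. Let $x_0\in\SO(V)$ be an involution whose $(-1)$-eigenspace has dimension $2l$ and square discriminant. Then $x_0\in\Omega$. The root system $\Sigma'$ of its centralizer is as in Lemma~\ref{estD}; put $N_2=|\Sigma'^+|$. Consider
$$\sum_\chi\frac{\chi(x_0)\,c(\chi)\,\ov{\chi(w)}}{\chi(1)}.$$
The characters $\lambda\St$ together contribute a term of valuation $N_1+N_2-N$. For any other $\chi$, Lemmas~\ref{estA} and~\ref{estD} give $2\delta_\Sigma(\chi)<N-a$ and $2\delta_{\Sigma'}(\chi)\le N-a$. By Lemma~\ref{valuation}, the term for $\chi$ has valuation greater than $N_1+N_2-N$. So the sum is not zero.

If $p\ne3$, it follows that $w\in x_0^Gy_0^G$. If $p=3$, then $\sum c(\chi)\chi$ is the permutation character of $G$ on the cosets of $Q$. Our sum is the average value of this character on $w^{-1}x_0^G$. Hence $w=xy$, where $x\in x_0^G$ and $y$ lies in a conjugate of $Q$. In both cases the conjugations can be effected in $G_0$, and projecting to $\Omega$ completes the proof.
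\end{proof}

\subsection{Generation}

By \cite{PTO}, the groups $\Omega_{4k}^+(q)$ with $k\ge3$ and $q$ odd are $(2,3)$-generated. So from now on we exclude the case in which $\varepsilon=+$, $p=3$ and $m$ is even.

An isometry of a $t$-dimensional orthogonal space of minus type has \emph{type $t^-$} if it is irreducible of order $q^{t/2}+1$. Its eigenvalues are the conjugates $\lambda^{q^i}$ of an element $\lambda$ with $\lambda^{q^{t/2}}=\lambda^{-1}$. An isometry of a $6$-dimensional space of plus type has \emph{type $6^+$} if its eigenvalues are the $\mu^{\pm q^i}$, where $\mu$ generates $\GF(q^3)^\times$. When $q$ is odd, each of these isometries has determinant $1$ and non-trivial spinor norm. So for every $q$, the orthogonal sum of two of them lies in the relevant group $\Omega$.

Choose $w\in\Omega$ as in Table~\ref{tab}. In case (c) we take $t=2m-4$, except that $t=8$ if $(m,q)=(7,2)$ and $t=14$ if $(m,q)=(11,2)$. Then $t>m$, and at least one of $t$ and $2m-t$ is divisible by $4$.

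\begin{table}[h]
\caption{The element $w$}\label{tab}
\begin{tabular}{|c|c|l|l|}
\hline
Case&$\varepsilon$&Conditions&$w$\\
\hline
(a)&$-$&$p\ne3$ or $4\nmid m$&Singer element\\
(b)&$-$&$p=3$ and $4\mid m$&$(2m-6)^-\perp6^+$\\
(c)&$+$&$p\ne3$&$t^-\perp(2m-t)^-$\\
(d)&$+$&$p=3$ and $m$ odd&$(2m-2)^-\perp2^-$\\
\hline
\end{tabular}
\end{table}

Let $\Lambda$ be the set of eigenvalues of $w$.

\begin{lemma}\label{spectrum}
The following hold.
\begin{enumerate}
\item $|\Lambda|=2m$, and $\Lambda$ contains no sixth root of unity.
\item If $p$ is odd, then no two distinct members of $\Lambda$ have product $-1$.
\item If $(\varepsilon,m,q)\ne(+,5,2)$, then $\zeta\Lambda\ne\Lambda$ for every $\zeta$ of multiplicative order $2$ or $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Eigenvalues on different summands have different degrees over $\GF(q)$, and (i) follows at once. Note that the $2$-dimensional summand in case (d) has eigenvalues of order $q+1\ge4$ in characteristic $3$.

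If two distinct eigenvalues have product $-1$, then $\Lambda$ contains some $\lambda$ and $-\lambda$ with $\lambda^2\ne-1$. These belong to the same summand, which cannot be $2$-dimensional. Let $j\ge3$ be the degree of $\lambda$, and let $r$ be a Zsigmondy prime for $\langle q,j\rangle$. Then $r$ divides the order of $\lambda$. On a summand of minus type we have $-\lambda=\lambda^{q^i}$ with $0<i<j$, so $r$ divides $q^i-1$. On the summand of type $6^+$ there is also the possibility that $r$ divides $q^i+1$. Both are impossible, and (ii) holds.

For (iii), take $\lambda$ on the largest summand, and let $j$ and $r$ be as before. The order of $\zeta\lambda$ is divisible by $r$. So if $\zeta\lambda\in\Lambda$, then $\zeta\lambda=\lambda^{q^i}$ with $0<i<j$. Again $r$ divides $q^i-1$, a contradiction.
\end{proof}

Write $w=xy$ as in Proposition~\ref{factor}, and set $H=\langle x,y\rangle$.

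\begin{lemma}\label{two}
If $\ov V$ is a reducible $H$-module, then it has exactly two composition factors, and $y^2+y+1$ has rank $1$ on each of them.
\end{lemma}

\begin{proof}
As $y^2+y+1$ has rank at most $2$ on $\ov V$, it suffices to show that it is non-zero on every composition factor $M$. Suppose that it vanishes on $M$. By Lemmas~\ref{quadratic} and~\ref{spectrum}(i), $\dim M=2$. Neither $x$ nor $y$ is scalar on $M$, so their determinants on $M$ are $-1$ and $1$. The two eigenvalues of $w$ on $M$ therefore have product $-1$. By Lemma~\ref{spectrum}(ii), $p=2$, and these eigenvalues are mutually inverse.

Every submodule of $\ov V$ is spanned by eigenvectors of $w$, and these vectors are singular. So the radical of any submodule is totally singular. Let $U$ be a maximal totally singular submodule. Then $U^\perp/U$ is an orthogonal sum of non-degenerate irreducible modules. The eigenvalues of $w$ on $U$ are the inverses of those on $\ov V/U^\perp$, so $M$ must be one of these summands. On the orthogonal plane $M$, the elements $y$ and $w$ have odd order and hence are rotations. Thus they commute on $M$, contrary to irreducibility.
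\end{proof}

\begin{lemma}\label{irred}
The group $H$ is absolutely irreducible on $V$.
\end{lemma}

\begin{proof}
Suppose not. Let $M_1$ and $M_2$ be the two composition factors of $\ov V$, and let $\Lambda=\Lambda_1\cup\Lambda_2$ be the corresponding partition of the eigenvalues of $w$. Since $\ov V$ is self-dual and defined over $\GF(q)$, both inversion and the map $\phi:\lambda\mapsto\lambda^q$ permute $\{\Lambda_1,\Lambda_2\}$. In particular, $\phi^2$ fixes $\Lambda_1$ and $\Lambda_2$.

Suppose first that $\Lambda_2=\Lambda_1^{-1}$, so that $M_2\cong M_1^*$ has dimension $m$. Then no even power of $\phi$ inverts an eigenvalue. So $w$ has no irreducible summand of minus type with dimension divisible by $4$. This excludes cases (c) and (d), and also case (a) with $m$ even. In case (b), $\phi^{m-3}$ inverts the eigenvalues on the larger summand, so $\phi$ interchanges $\Lambda_1$ and $\Lambda_2$. This is impossible because $\phi^3$ fixes $\mu$.

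We are left with case (a) and $m$ odd. Here $\Lambda_1$ is the $\phi^2$-orbit of an eigenvalue $\lambda$. The determinant of $w$ on $M_1$ is $\lambda^{ss'}$, where $s=(q^m+1)/(q+1)$ and $s'=(q^m-1)/(q-1)$. As $s'\equiv1\pmod{q+1}$, this determinant has order $(q+1)/\gcd(2,q-1)>1$. We obtain a contradiction by showing that $x$ and $y$ both have determinant $1$ on $M_1$. For $x$ this is clear if $p=2$, and otherwise the determinant is $(-1)^l=1$. For $y$ it is clear if $p=3$. If $p\ne3$, then Lemma~\ref{two} shows that $y$ has a $1$-dimensional fixed space on $M_1$. Now $x$ has an eigenspace of dimension at least $(m+1)/2$ on $M_1$, and it shares no eigenvector with $y$. So the other two eigenspaces of $y$ have dimension at most $(m-1)/2$, and hence both have exactly this dimension. Thus $y$ has determinant $1$, as required.

Now suppose that $\Lambda_1$ and $\Lambda_2$ are both closed under inversion. Then $\ov V=M_1\perp M_2$, and both summands have even dimension. If $p\ne3$, then $y$ has a $1$-dimensional fixed space on $M_1$, while its other two eigenspaces have equal dimension. This is impossible. Hence $p=3$, and $y$ has exactly one Jordan block of size $3$ on each $M_i$.

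In case (a), $\phi$ is transitive on $\Lambda$ and so interchanges $M_1$ and $M_2$. Thus $m=\dim M_1$ is even, whence $m\equiv2\pmod4$ and $l$ is odd. The $(-1)$-eigenspace of $x$ on $M_1$ has dimension $l$, so $x$ has determinant $-1$ there. But $w$ and $y$ both have determinant $1$ on $M_1$, a contradiction.

In case (d), the eigenvalues on the plane satisfy $\lambda^q=\lambda^{-1}$. In case (b), $\phi^3$ fixes $\mu$. So in both cases $\phi$ fixes $\Lambda_1$ and $\Lambda_2$, and $M_1$ and $M_2$ are the two summands in Table~\ref{tab}. In case (d) one of them is a plane, which cannot carry a Jordan block of size $3$. In case (b) one of them has dimension $6$. Jordan blocks of size $2$ occur in pairs in an orthogonal group, so $y$ has blocks of sizes $3,1,1,1$ on this summand. Its $4$-dimensional fixed space then meets an eigenspace of $x$. This final contradiction proves the lemma.
\end{proof}

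\begin{lemma}\label{nofield}
If $(\varepsilon,m,q)\ne(+,5,2)$, then $H$ is not an extension field group.
\end{lemma}

\begin{proof}
Suppose that $H$ normalizes an extension field $K$. We may assume that $K$ has prime degree $r$ over $\GF(q)$. By Lemma~\ref{irred}, $H$ does not centralize $K$, so it maps onto the Galois group of $K$. Since $x^2=y^3=1$, we have $r\in\{2,3\}$, and exactly one of $x$ and $y$ has non-trivial image. Thus $w$ permutes the $r$ eigenspaces of $K$ on $\ov V$ cyclically. As $w$ is semisimple, $r\ne p$. Therefore $\Lambda$ is invariant under multiplication by the $r$th roots of unity, contrary to Lemma~\ref{spectrum}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{orth}]
We show that $H=\Omega$. Then $x$ and $y$ are both non-trivial, and so have orders $2$ and $3$.

In case (a) the result follows from Theorem~\ref{Singer} and Lemma~\ref{nofield}. In the other cases let $t$ be the dimension of the larger summand of $w$. Then $m<t\le2m-2$, and $H$ contains an element of order $q^{t/2}+1$. Theorem~\ref{ppd} and Lemmas~\ref{irred} and~\ref{nofield} give $H=\Omega$ unless $(t,q)$ is one of the pairs excluded in Theorem~\ref{ppd}. By the choice of $t$, this happens only for $\Omega_{10}^+(2)$, $\Omega_{10}^+(5)$ and $\Omega_{16}^+(2)$.

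The maximal subgroups of the first two groups are listed in \cite[Chapter 8]{BHR}. Those of $\Omega_{10}^+(2)$ are all reducible. In $\Omega_{10}^+(5)$ the order of $w$ is divisible by $7\cdot13$, and no irreducible maximal subgroup has order divisible by both of these primes. So Lemma~\ref{irred} gives $H=\Omega$ in these two cases.

Finally let $\Omega=\Omega_{16}^+(2)$. Here $w$ has order $65$, and $13$ is a Zsigmondy prime for $\langle2,12\rangle$, so the main theorem of \cite{GPPS} applies. Suppose that $H<\Omega$. The classical, reducible and extension field examples have been excluded. The imprimitive examples are monomial, and so are reducible over $\GF(2)$, while Example 2.5 requires $q$ to be odd. Among Examples 2.6 to 2.9, a group of degree $16$ over $\GF(2)$ with an element of order $65$ is an alternating or symmetric group acting on its deleted permutation module. On such a module every element of order $3$ fixes a subspace of dimension at least $4$. As $y$ fixes only a plane, we have a contradiction.
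\end{proof}

\section{Proof of Theorem~\ref{main}}\label{S6}

\begin{proof}[Proof of Theorem~\ref{main}]
We go through the classification of the finite simple groups. Among the alternating groups, exactly $\Alt(6)$, $\Alt(7)$ and $\Alt(8)$ fail to be $(2,3)$-generated \cite{Miller}. Among the sporadic groups, exactly $\M_{11}$, $\M_{22}$, $\M_{23}$ and $\mathrm{McL}$ fail \cite{Woldar}. Among the exceptional groups of Lie type, exactly the Suzuki groups and $\mathrm G_2(2)'\cong\PSU_3(3)$ fail \cite{LM}.

The linear groups that fail are $\PSL_2(9)\cong\Alt(6)$, $\PSL_3(4)$ and $\PSL_4(2)\cong\Alt(8)$, by \cite{PelL}. The unitary groups that fail are $\PSU_3(3)$, $\PSU_3(5)$, $\PSU_4(2)\cong\PSp_4(3)$, $\PSU_4(3)$ and $\PSU_5(2)$, by \cite{PTU}. The symplectic groups of dimension at least $4$ that fail are the groups $\PSp_4(q)$ in characteristic $2$ or $3$, by \cite{LS,CDM,Pel7,PTS}. The orthogonal groups of odd dimension at least $7$ in odd characteristic are all $(2,3)$-generated \cite{Pel7,PTO}. In dimension $8$, exactly $\Omega_8^+(2)$ and $\POmega_8^+(3)$ fail \cite{Vs,PT8}.

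There remain the groups $\POmega_{2m}^\varepsilon(q)$ with $m\ge5$. Each is a non-abelian simple quotient of $\Omega_{2m}^\varepsilon(q)$, and so is $(2,3)$-generated by Theorem~\ref{orth}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ber} \'A. Bereczky, Maximal overgroups of Singer elements in classical groups, \emph{J. Algebra} 234 (2000), 187--206.

\bibitem{BLST} R. Bezrukavnikov, M. W. Liebeck, A. Shalev and P. H. Tiep, Character bounds for finite groups of Lie type, \emph{Acta Math.} 221 (2018), 1--57.

\bibitem{BHR} J. N. Bray, D. F. Holt and C. M. Roney-Dougal, \emph{The maximal subgroups of the low-dimensional finite classical groups}, London Math. Soc. Lecture Note Ser. 407, Cambridge University Press, 2013.

\bibitem{Carter} R. W. Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.

\bibitem{CDM} M. Cazzola and L. Di Martino, $(2,3)$-generation of $\PSp(4,q)$, $q=p^n$, $p\ne2,3$, \emph{Results Math.} 23 (1993), 221--232.

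\bibitem{DL} P. Deligne and G. Lusztig, Representations of reductive groups over finite fields, \emph{Ann. of Math.} 103 (1976), 103--161.

\bibitem{FMP} B. Fairbairn, K. Magaard and C. Parker, Generation of finite quasisimple groups with an application to groups acting on Beauville surfaces, \emph{Proc. London Math. Soc.} 107 (2013), 744--798. Numbered statements refer to the October 2010 version, arXiv:1010.3500.

\bibitem{Feit} W. Feit, On large Zsigmondy primes, \emph{Proc. Amer. Math. Soc.} 102 (1988), 29--36.

\bibitem{GP} M. Geck and G. Pfeiffer, \emph{Characters of finite Coxeter groups and Iwahori--Hecke algebras}, Oxford University Press, 2000.

\bibitem{Gow} R. Gow, Commutators in finite simple groups of Lie type, \emph{Bull. London Math. Soc.} 32 (2000), 311--315.

\bibitem{GPPS} R. Guralnick, T. Penttila, C. E. Praeger and J. Saxl, Linear groups with orders having certain large prime divisors, \emph{Proc. London Math. Soc.} 78 (1999), 167--214.

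\bibitem{HLRV} T. Hausel, E. Letellier and F. Rodriguez-Villegas, Arithmetic harmonic analysis on character and quiver varieties II, \emph{Adv. Math.} 234 (2013), 85--128.

\bibitem{LS} M. W. Liebeck and A. Shalev, Classical groups, probabilistic methods, and the $(2,3)$-generation problem, \emph{Ann. of Math.} 144 (1996), 77--125.

\bibitem{LST} M. W. Liebeck, A. Shalev and P. H. Tiep, Character ratios, representation varieties and random generation of finite groups of Lie type, \emph{Adv. Math.} 374 (2020), 107386.

\bibitem{LM} F. L\"ubeck and G. Malle, $(2,3)$-generation of exceptional groups, \emph{J. London Math. Soc.} 59 (1999), 109--122.

\bibitem{Lu} G. Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Studies 107, Princeton University Press, 1984.

\bibitem{Miller} G. A. Miller, On the groups generated by two operators, \emph{Bull. Amer. Math. Soc.} 7 (1901), 424--426.

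\bibitem{Pel7} M. A. Pellegrini, The $(2,3)$-generation of the classical simple groups of dimensions $6$ and $7$, \emph{Bull. Aust. Math. Soc.} 93 (2016), 61--72.

\bibitem{PelL} M. A. Pellegrini, The $(2,3)$-generation of the special linear groups over finite fields, \emph{Bull. Aust. Math. Soc.} 95 (2017), 48--53.

\bibitem{PTU} M. A. Pellegrini and M. C. Tamburini Bellani, The $(2,3)$-generation of the finite unitary groups, \emph{J. Algebra} 549 (2020), 319--345.

\bibitem{PTS} M. A. Pellegrini and M. C. Tamburini Bellani, The $(2,3)$-generation of the finite symplectic groups, \emph{J. Algebra} 598 (2022), 156--193.

\bibitem{PT8} M. A. Pellegrini and M. C. Tamburini Bellani, The $(2,3)$-generation of the finite $8$-dimensional orthogonal groups, \emph{J. Group Theory} 26 (2023), 333--356.

\bibitem{PTO} M. A. Pellegrini and M. C. Tamburini Bellani, The $(2,3)$-generation of the finite simple odd-dimensional orthogonal groups, \emph{J. Aust. Math. Soc.} 117 (2024), 130--148.

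\bibitem{SS} T. A. Springer and R. Steinberg, Conjugacy classes, in \emph{Seminar on algebraic groups and related finite groups}, Lecture Notes in Math. 131, Springer, 1970, 167--266.

\bibitem{Vs} M. A. Vsemirnov, More classical groups which are not $(2,3)$-generated, \emph{Arch. Math.} 96 (2011), 123--129.

\bibitem{Woldar} A. J. Woldar, On Hurwitz generation and genus actions of sporadic groups, \emph{Illinois J. Math.} 33 (1989), 416--437.

\end{thebibliography}

\end{document}
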